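\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black]{hyperref}

\setlist{itemsep=3pt,topsep=5pt}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{thmnn}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\eps}{\varepsilon}

\begin{document}

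\title[Preperiodic points of bounded degree]{A bound of exponent $1+\eps$ for the number of preperiodic points of bounded degree of $z^d+c$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, $d\ge2$ and $\eps>0$. We prove that, for all but finitely many $c\in K$, the polynomial $f=z^d+c$ has
$O(D^{1+\eps})$ preperiodic points of degree at most $D$ over $K$, and that $f^n(z)-z$ has $O(d^{\eps n})$ irreducible factors; so
almost all of its $d^n$ roots have degree at least $d^{(1-2\eps)n}$. The exponent $1$ cannot be lowered. For these maps, the result
replaces the exponential lower bounds of Yap and of Dinh and Yap for Galois orbits of periodic points by nearly optimal ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a polynomial of degree $d\ge2$ over a number field $K$, write $f^n$ for its $n$-th iterate, and let $N_f(D)$ be the number
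of preperiodic points of $f$ in $\Kbar$ of degree at most $D$ over $K$. Northcott \cite{Nor} proved that $N_f(D)$ is finite, and his
argument gives $N_f(D)\le\exp(O(D^2))$. The true size depends on how the dynatomic polynomials of $f$ factor over $K$, a problem studied
since the work of Vivaldi and Hatjispyros \cite{VH} and of Morton and Patel \cite{MP}. For $f=z^d$ they have many factors, and the
roots of unity give $N_f(D)\gg D^2$. For a map with no special structure one expects them to be close to irreducible, and so
$$N_f(D)=D^{1+o(1)}.$$

For $z^d+c$ with $c$ an indeterminate the dynatomic polynomials are irreducible, by Bousch \cite{Bou}, Lau and Schleicher \cite{LS} and
Morton \cite{Mor}. Specialising $c$, as in Krumm \cite{Kru}, treats one period at a time. For a fixed map and growing period much less
is known. Baker \cite{Bak} proved that a single extension of degree $D$ contains $O(D\log D)$ preperiodic points, and Benedetto
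\cite{Ben} obtained a bound of the same shape in the number of bad places. Yap \cite{Yap} and Dinh and Yap \cite{DY}, working also in
higher dimension, showed that there is $\lambda>1$ such that almost all points of period $n$ have degree at least $\lambda^n$. These
results, like the quantitative equidistribution theorem of Favre and Rivera-Letelier \cite{FRL}, hold for $z^d$ as well, and no argument
that applies to $z^d$ can give an exponent below $2$ for $N_f(D)$.

Throughout, $f=z^d+c$ with $c\in K$, and $h$ is the absolute logarithmic Weil height. For a place $v$ of $K$ put $n_v=[K_v:\QQ_v]$. Let
$S$ consist of the archimedean places and the places with $|c|_v>1$, and put
$$s=\sum_{v\in S}n_v,\qquad\theta=\frac1s\sum_{v\in S}n_v\log^+|c|_v=\frac{[K:\QQ]\,h(c)}s.$$
Thus $s$ counts the bad places, and $\theta$ is the average logarithmic size of $c$ at these places. If $c$ is an algebraic integer, then
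$s=[K:\QQ]$ and $\theta=h(c)$. Degrees, conjugates and Galois orbits are always taken over $K$.

Our main result gives the expected exponent, up to $\eps$, as soon as $\theta$ is large in terms of $\eps$.

\begin{mainthm}\label{thm:main}
Let $0<\eps\le1$. There are $\theta_0,C>0$, depending only on $d$ and $\eps$, such that if $\theta\ge\theta_0$ then, for every $D\ge1$,
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item the preperiodic points of $f$ of degree at most $D$ form at most $C\,s^{1+\eps}D^{\eps}$ Galois orbits;
\item $N_f(D)\le C\,(sD)^{1+\eps}$.
\end{enumerate}
\end{mainthm}

Over a given number field the hypothesis excludes only finitely many parameters.

\begin{corollary}\label{cor:K}
Fix $K$, $d$ and $\eps$. Then $\theta\ge\theta_0$, and hence $N_f(D)=O(D^{1+\eps})$, for all but finitely many $c\in K$. When $c$ is
integral, the implied constant does not depend on $c$.
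\end{corollary}

\begin{proof}
A finite place $v\in S$ above the prime $p$ has $\log|c|_v\ge(\log p)/[K:\QQ]$. So there is a finite set $S_0$ of places, depending only
on $K$ and $\theta_0$, such that $\log|c|_v\ge2\theta_0$ for $v\in S\setminus S_0$. If $\theta<\theta_0$, then
$$[K:\QQ]\,h(c)\ <\ \theta_0s\ \le\ \theta_0\sum_{v\in S_0}n_v+\tfrac12[K:\QQ]\,h(c).$$
This bounds $h(c)$, and leaves finitely many $c$. For the others apply Theorem \ref{thm:main}.
\end{proof}

For $d=2$ this covers all quadratic polynomials over $K$ outside finitely many conjugacy classes. The exponent $1$ is best possible: if
$d\le d^n\le D<d^{n+1}$, the roots of $f^n(z)-z$ give $N_f(D)>D/d$. For these roots we have the following statement, which bounds in
particular the number of factors of the $n$-th dynatomic polynomial, a divisor of $f^n(z)-z$.

\begin{mainthm}\label{thm:periodic}
Let $0<\eps\le1$. There are $\theta_0,C>0$, depending only on $d$ and $\eps$, such that if $\theta\ge\theta_0$ then, for every $n\ge1$,
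\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item $f^n(z)-z$ has $d^n$ distinct roots and at most $C\,s\,d^{\eps n}$ irreducible factors over $K$;
\item all but at most $C\,s\,d^{(1-\eps)n}$ of these roots have degree greater than $d^{(1-2\eps)n}$.
\end{enumerate}
\end{mainthm}

These theorems fall short of the full expectation in two ways. We do not prove that the dynatomic polynomials are irreducible. Also, for
a fixed $c$ we cannot let $\eps$ tend to $0$: the proof allows $\eps$ of the order of $(\log\theta)/\theta$, and no smaller.

The proof compares Galois orbits through their power sums. Power sums were used by Dubickas and Konyagin \cite{DK} to count integer
polynomials of bounded Mahler measure. Here we show that two products of minimal polynomials of preperiodic points can first differ only
at very special indices. For $n\ge1$ let $\ell\ge0$ be least with $n\le d^\ell$, and define the \emph{weight} $w(n)$ to be the sum of the
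base-$d$ digits of $d^\ell-n$. A typical $n$ has weight about $\frac12(d-1)\ell$. We prove the following.

\begin{thmnn}
Let $\theta\ge1$, and let $F_1\ne F_2$ be monic polynomials over $K$ of the same degree $N\ge2$, all of whose roots are preperiodic. If
$F_1-F_2$ has degree $N-n$, then
$$w(n)\ \le\ C\Bigl(1+\frac{\log N}\theta\Bigr),$$
where $C$ depends only on $d$.
\end{thmnn}

By Newton's identities, $n$ is the first index at which the power sums of the roots of $F_1$ and $F_2$ differ, so this is a case of
Theorem \ref{thm:gap}. For example, $F_1=f^k-f^i$ and $F_2=f^k-f^j$ with $j<i<k$ give $n=d^k-d^i$, of weight at most $1$. For $c=0$, in
contrast, the pairs $z^n$ and $z^n-1$ give every $n$. Integers of small weight are rare. If there were many Galois orbits, the pigeonhole
principle would produce two different products that cannot first differ at any such integer, a contradiction.

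To bound the weight we work at a place where $|c|_v$ is large. There the preperiodic points lie in $d^j$ very small \emph{cells} of level
$j$, for each $j$. If the power sums of $F_1$ and $F_2$ agree below $n$, then the numbers of their roots in a cell of level slightly less
than $\log_dn$ are nearly equal, because the indicator function of the cell is close to a polynomial of degree less than $n$. Since these
numbers are integers, they are equal (Lemma \ref{lem:mass}). The roots can therefore be paired off inside the cells, and the difference of
the $n$-th power sums becomes a sum of integrals of a polynomial of degree $n-1$ over very short segments. For a suitable polynomial, each
unit of $w(n)$ gains a factor $|c|_v^{-1/d}$ (Proposition \ref{prop:local}), and the product formula finishes the argument.

Table \ref{tab:history} places our bounds next to the earlier ones. The implied constants may depend on $f$ and $K$.

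\begin{table}[h!]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
Result & Restriction on $f$ & Reference\\
\hline
$N_f(D)\le\exp(O(D^2))$ & none & Northcott \cite{Nor}\\
\hline
$O(D\log D)$ preperiodic points in one field of degree $D$ & none & Baker \cite{Bak}\\
\hline
almost all points of period $n$ have degree $\ge\lambda^n$, some $\lambda>1$ & none & \cite{Yap,DY}\\
\hline
$N_f(D)=O(D^{1+\eps})$ & $z^d+c$, $\theta\ge\theta_0$ & Theorem \ref{thm:main}\\
\hline
almost all points of period $n$ have degree $\ge d^{(1-2\eps)n}$ & $z^d+c$, $\theta\ge\theta_0$ & Theorem \ref{thm:periodic}\\
\hline
\end{tabular}
\vspace{4pt}
\caption{Degrees of preperiodic points of a fixed polynomial.}\label{tab:history}
\end{table}

The same count applies to points of very small canonical height $\hh_f$, and so bears on the dynamical Lehmer problem
\cite[Conj.~3.25]{Sil}. When $d$ is a prime power and $c$ is integral, Mello \cite{Mel} proved $\hh_f(\alpha)\ge D^{-1-o(1)}$ for
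non-preperiodic $\alpha$ of degree $D$, after bounds of Habegger and Schmidt \cite{HS} for postcritically finite maps. For general $d$ and
$c$, Baker's theorem \cite{Bak} gives $\exp(-O(D\log D))$. We also obtain information on iterated preimages of a non-periodic point, for
which Jones and Levy \cite{JL} conjecture that the number of Galois orbits stays bounded.

\begin{mainthm}\label{thm:small}
Let $0<\eps\le1$. There are $\theta_0,C>0$, depending only on $d$ and $\eps$, such that the following holds if $\theta\ge\theta_0$.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item Every non-preperiodic $\alpha\in\Kbar$ of degree $D$ satisfies $\hh_f(\alpha)\ge\exp(-C\,s^{1+\eps}D^\eps)$.
\item If $b\in K$ is not periodic, there is $C_b>0$, independent of $n\ge1$, such that $f^n(z)-b$ has at most $C_b\,d^{\eps n}$ distinct
irreducible factors over $K$, each of degree at least $(n/C_b)^{1/\eps}$.
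\end{enumerate}
\end{mainthm}

This is of interest only outside the setting of \cite{Mel}, for instance for $z^6+c$, or for $z^2+c$ with $c\in\QQ$ of denominator
divisible by $8$.

Section \ref{sec:setting} states a general bound for the number of irreducible factors. Section \ref{sec:cells} describes the cells,
Section \ref{sec:gap} bounds the weight, and Section \ref{sec:count} proves the general bound. Theorems \ref{thm:main} and
\ref{thm:periodic} are deduced in \S\ref{sec:preperiodic}, and Theorem \ref{thm:small} in \S\ref{sec:small}.

\section{Confined points}\label{sec:setting}

In this section we introduce the points whose first $k$ iterates stay bounded at every place, and state the bound from which the three
theorems follow. It is proved in \S\S\ref{sec:cells}--\ref{sec:count}.

For a place $v$ of $K$ let $\CC_v$ be the completion of an algebraic closure of $K_v$, with $|\cdot|_v$ extending the usual or the
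$p$-adic absolute value of $\QQ$. The product formula reads $\sum_vn_v\log|x|_v=0$ for $x\in K^\times$. A non-zero rational integer $m$
satisfies
\begin{equation}\label{eq:integer}
|m|^{-1}\ \le\ |m|_v\ \le\ |m|
\end{equation}
at every place. Put $\rho_v=\max\{1,|c|_v\}^{1/d}$, so that
\begin{equation}\label{eq:rho}
\sum_{v\in S}n_v\log\rho_v=\frac{s\theta}d,\qquad[K:\QQ]\le s.
\end{equation}
The local canonical height $\lambda_v(z)=\lim_nd^{-n}\log^+|f^n(z)|_v$ is non-negative, satisfies $\lambda_v\circ f=d\lambda_v$, and equals
$\log^+|z|_v$ when $v\notin S$. For $v\in S$ and $k\ge0$ put
$$U_{v,k}=\{z\in\CC_v:\ |f^k(z)|_v\le3\rho_v\}.$$
The constants $C_0,C_1,C_2,C_3$ below are positive and depend only on $d$.

These sets are nested, and contain the points of small local height.

\begin{lemma}\label{lem:escape}
Let $v\in S$ and $k\ge0$. Then $U_{v,k+1}\subseteq U_{v,k}$, and $z\in U_{v,k}$ whenever $\lambda_v(z)\le d^{-k}\log\frac32$.
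\end{lemma}

\begin{proof}
If $|x|_v>3\rho_v$, then $|c|_v<|x|_v^d/9$, so $|f(x)|_v\ge\frac89|x|_v^d$. Hence $|f(x)|_v>|x|_v$ and $|f(x)|_v/2\ge(|x|_v/2)^d$.
Iterating gives $\lambda_v(x)\ge\log(|x|_v/2)>\log\frac32$. For $z\notin U_{v,k}$ apply this to $x=f^k(z)$.
\end{proof}

\begin{definition}\label{def:confined}
A point $\alpha\in\Kbar$ is \emph{$k$-confined} if all its conjugates in $\CC_v$ lie in $U_{v,k}$ for every $v\in S$, and have absolute
value at most $1$ for every $v\notin S$.
\end{definition}

All local heights of a preperiodic point vanish, so such a point is $k$-confined for every $k$. The following bound says that a polynomial
has few factors if its roots are confined for a number of steps equal to the logarithm of its degree.

\begin{theorem}\label{thm:factors}
Let $k\ge1$, let $F\in K[z]$ be a non-zero polynomial of degree at most $d^k$ all of whose roots are $k$-confined, and let $R$ be the number
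of its distinct monic irreducible factors. Then
$$R\ \le\ C_0\,s\,k^2\,\tau^{C_0}\exp\Bigl(C_0\,k\,\frac{\log\tau}\tau\Bigr)\qquad\text{for every real }\tau\text{ with }3\le\tau\le\theta.$$
In particular, for every $\eps>0$ there are $\theta_\eps$ and $A_\eps$, depending only on $d$ and $\eps$, such that
\begin{equation}\label{eq:factors}
R\ \le\ A_\eps\,s\,d^{\eps k}\qquad\text{if }\theta\ge\theta_\eps.
\end{equation}
\end{theorem}

The second assertion follows from the first on taking $\tau=\theta_\eps\ge3$ with $C_0(\log\tau)/\tau\le\frac\eps2\log d$.

We use the basis of polynomials formed from products of iterates, which comes from Baker and Rumely \cite{BR} and Baker \cite{Bak}, and
appears in this form in \cite{HS,Mel}. For $m\ge0$ with base-$d$ expansion $m=\sum_ie_id^i$ put
$$B_m=\prod_i(f^i)^{e_i}\in\ZZ[c][z],$$
where $f^0=z$ and the exponents $e_i$ denote ordinary powers. Then $B_m$ is monic of degree $m$. If $k\ge1$ and $m\le d^k$, only the
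iterates with $i\le k$ occur and $\sum_ie_i\le(d-1)k$. So Lemma \ref{lem:escape} gives
\begin{equation}\label{eq:basis}
|B_m(z)|_v\ \le\ (3\rho_v)^{(d-1)k}\qquad(v\in S,\ z\in U_{v,k},\ 0\le m\le d^k).
\end{equation}

\section{Cells at a place where \texorpdfstring{$c$}{c} is large}\label{sec:cells}

In this section we divide $U_{v,j}$ into cells, bound their size, and approximate their indicator functions by polynomials. The division
is the usual coding of a disconnected Julia set, used for arithmetic purposes in \cite{CG,Ben,Ing}.

We fix $v\in S$, archimedean or not, and drop it from the notation. Throughout the section we assume
$$\rho\ \ge\ \rho_0:=2^{d+12}d^6.$$
Choose $\gamma\in\CC_v$ with $\gamma^d=-c$, so that $|\gamma|=\rho$, and let $\mu_d\subset\CC_v$ be the group of $d$-th roots of unity.
Distinct $\zeta,\xi\in\mu_d$ satisfy $|\zeta-\xi|\ge1/d$. Indeed, at an archimedean place $|\zeta-\xi|\ge2\sin(\pi/d)$, and at a finite
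place the $d-1$ numbers $|\zeta-\xi|$ with $\xi\ne\zeta$ are at most $1$ and have product $|d|_v\ge1/d$. For $\xi\in\mu_d$ put
$$L_\xi(z)=\frac1d\sum_{m=0}^{d-1}\Bigl(\frac z{\xi\gamma}\Bigr)^m.$$

Each point of $U_1$ is near exactly one root of $f$, and the polynomials $L_\xi$ detect which one.

\begin{lemma}\label{lem:symbol}
For every $z\in U_1$ there is a unique $\zeta(z)\in\mu_d$ with $|z-\zeta(z)\gamma|\le3d^2$. Moreover $|1-L_{\zeta(z)}(z)|\le6d^3/\rho$, and
$|L_\xi(z)|\le6d^3/\rho$ for $\xi\ne\zeta(z)$.
\end{lemma}

\begin{proof}
We have $\sum_\xi L_\xi=1$ and $(z-\xi\gamma)L_\xi(z)=\xi f(z)/(d\gamma^{d-1})$. By \eqref{eq:integer}, for $z\in U_1$,
$$|z-\xi\gamma|\,|L_\xi(z)|\ \le\ 3d\,\rho^{2-d}\ \le\ 3d.$$
Some $\zeta$ has $|L_\zeta(z)|\ge1/d$, and then $|z-\zeta\gamma|\le3d^2$. For $\xi\ne\zeta$ we get
$|z-\xi\gamma|\ge\rho/d-3d^2\ge\rho/(2d)>3d^2$. This gives uniqueness, and also $|L_\xi(z)|\le6d^2/\rho$. Summing over $\xi\ne\zeta$ bounds
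$|1-L_\zeta(z)|$.
\end{proof}

If $z\in U_j$, then $f^i(z)\in U_1$ for $i<j$. A \emph{cell of level $j$} is the set of all $z\in U_j$ for which the sequence
$\bigl(\zeta(f^i(z))\bigr)_{0\le i<j}$ has a prescribed value. These cells partition $U_j$, and the only cell of level $0$ is $U_0$.

The next lemma shows that cells are small, and controls the iterates of $f$ on a disc joining two points of a cell.

\begin{lemma}\label{lem:size}
Let $a\ne b$ lie in the same cell of level $j\ge0$.
\begin{enumerate}[label=\rm(\alph*)]
\item $|f^i(b)-f^i(a)|\le6\rho\,(2d/\rho)^{(d-1)(j-i)}$ for $0\le i\le j$.
\item If $|z-a|\le|b-a|$, then $|f^i(z)|\le30\rho$ for $i\le j$, and $|f^i(z)|\le(30\rho)^{d^{\,i-j}}$ for $i\ge j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a_i,b_i,z_i$ for the images of $a,b,z$ under $f^i$, and $\delta_i=|b_i-a_i|$.

(a) Let $i<j$. As $\zeta(a_i)=\zeta(b_i)$, every $\xi\in\mu_d\setminus\{1\}$ satisfies $|b_i-\xi a_i|\ge\rho/d-6d^2\ge\rho/(2d)$. From
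$b_{i+1}-a_{i+1}=\prod_{\xi\in\mu_d}(b_i-\xi a_i)$ we get $\delta_{i+1}\ge(\rho/2d)^{d-1}\delta_i$. Since $\delta_j\le6\rho$, this proves
(a). It also shows that $\delta_i>0$ for $i\le j$, and that $\sum_{i<j}\delta_i\le24d$.

(b) Let $i<j$, so that $|a_i|\ge\rho/2$. For $|x-a_i|\le\rho/2$ the binomial theorem and \eqref{eq:integer} give
\begin{equation}\label{eq:linear}
f(x)-f(a_i)=f'(a_i)\,(x-a_i)\,(1+\eta),\qquad|\eta|\le d\,2^{d+1}|x-a_i|/\rho.
\end{equation}
Put $\eta_i=d\,2^{d+2}\delta_i/\rho$. Then $\sum_{i<j}\eta_i\le96\cdot2^dd^2/\rho<1/10$, so $\prod_{i<j}(1+\eta_i)/(1-\eta_i)\le2$. We claim
that
$$\frac{|z_i-a_i|}{\delta_i}\ \le\ \prod_{m<i}\frac{1+\eta_m}{1-\eta_m}\qquad(0\le i\le j).$$
This holds for $i=0$. If it holds for some $i<j$, then $|z_i-a_i|\le2\delta_i\le\rho/2$, and we obtain it for $i+1$ by dividing
\eqref{eq:linear} for $x=z_i$ by \eqref{eq:linear} for $x=b_i$. Hence $|z_i|\le|a_i|+2\delta_i\le15\rho$ for $i\le j$. The bound for
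$i\ge j$ follows by iterating the inequality $2\max\{|f(x)|,\rho\}\le(2\max\{|x|,\rho\})^d$, valid for all $x\in\CC_v$.
\end{proof}

We now approximate the indicator function $\mathbf 1_V$ of a cell $V$. It will be important that the degree grows only linearly with the
precision $t$.

\begin{lemma}\label{lem:indicator}
Let $V$ be a cell of level $j$, and $t\ge1$ an integer. There is $E\in\CC_v[z]$ of degree less than $2td^j$ such that
$|E(z)-\mathbf 1_V(z)|\le2^j\rho^{-t/2}$ for all $z\in U_j$.
\end{lemma}

\begin{proof}
Consider the binomial tail
$$H(x)=\sum_{m=t}^{2t-1}\binom{2t-1}m\,x^m(1-x)^{2t-1-m}.$$
It satisfies $H(x)+H(1-x)=1$, and $|H(x)|\le(8|x|)^t$ for $|x|\le1$. By Lemma \ref{lem:symbol}, on $U_1$ the polynomial $H\circ L_\xi$
differs from the indicator function of the condition $\zeta(z)=\xi$ by at most $(48d^3/\rho)^t\le\rho^{-t/2}$. Let
$(\xi_i)_{i<j}$ be the sequence defining $V$, and put
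$$E=\prod_{i<j}H\circ L_{\xi_i}\circ f^i.$$
Its degree is at most $(2t-1)(d-1)\sum_{i<j}d^i<2td^j$. At a point of $U_j$ each factor is $0$ or $1$ plus an error of size at most
$\rho^{-t/2}\le1$. Expanding the product gives $\mathbf 1_V(z)$ and $2^j-1$ further terms, each of size at most $\rho^{-t/2}$.
\end{proof}

\section{The first non-zero power sum}\label{sec:gap}

In this section we show that the first non-zero power sum of an integer combination of confined points has an index of small weight.

A \emph{divisor} over a field of characteristic $0$ is a finite formal sum $\nu=\sum_am_a[a]$ of distinct elements $a$ of the field, with
$m_a\in\ZZ$. Put $\|\nu\|=\sum_a|m_a|$, with the ordinary absolute value, and $\nu(P)=\sum_am_aP(a)$ for a polynomial $P$. The \emph{mass}
of $\nu$ on a set $V$ is the integer $\sum_{a\in V}m_a$. The \emph{order} of $\nu\ne0$ is the least $n\ge0$ with $\nu(z^n)\ne0$. By Lagrange
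interpolation, it is less than the number of points in the support of $\nu$. If $\nu$ has order $n$, then
\begin{equation}\label{eq:monic}
\nu(P)=0\quad\text{if }\deg P<n,\qquad\nu(P)=\nu(z^n)\quad\text{if $P$ is monic of degree }n.
\end{equation}

\subsection{The local estimate}
Fix $v\in S$, an integer $k\ge1$ and a real number $M\ge1$. Let $\nu\ne0$ be a divisor over $\CC_v$, supported in $U_{v,k}$, with
$\|\nu\|\le M$ and with order $n$ satisfying $1\le n\le d^k$. Write $\rho=\rho_v$.

The first step turns an approximate vanishing of masses into an exact one, using that the multiplicities are integers.

\begin{lemma}\label{lem:mass}
Suppose $\rho\ge\rho_0$. Let $t\ge1$ and $j\ge0$ be integers with $\rho^t>4^kM^4$ and $2td^j\le n$. Then $\nu$ has mass $0$ on every cell
of level $j$.
\end{lemma}

\begin{proof}
We have $j\le k$, so $\nu$ is supported in $U_{v,j}$. Let $m$ be its mass on a cell $V$ of level $j$, and take $E$ as in Lemma
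\ref{lem:indicator}. Then $\nu(E)=0$ by \eqref{eq:monic}, so
$$|m|_v=\Bigl|\sum_am_a\bigl(\mathbf 1_V(a)-E(a)\bigr)\Bigr|_v\ \le\ M\,2^j\rho^{-t/2}\ <\ \frac1M.$$
Since $m$ is an integer with $|m|\le M$, \eqref{eq:integer} forces $m=0$.
\end{proof}

We also need a mean value inequality that holds at all places.

\begin{lemma}\label{lem:meanvalue}
Let $P\in\CC_v[z]$ have degree $n\ge1$, and let $a,b\in\CC_v$. Then
$$|P(b)-P(a)|_v\ \le\ n\,|b-a|_v\,\sup\bigl\{|P'(z)|_v:\ |z-a|_v\le|b-a|_v\bigr\}.$$
\end{lemma}

\begin{proof}
Write $P'(a+(b-a)u)=\sum_{m<n}\beta_mu^m$. Each $|\beta_m|_v$ is at most the supremum in the statement. This is Cauchy's inequality if $v$
is archimedean, and otherwise it holds because the Gauss norm is the supremum on the closed unit disc. Now
$P(b)-P(a)=(b-a)\sum_{m<n}\beta_m/(m+1)$. In the archimedean case the sum has $n$ terms and $|1/(m+1)|_v\le1$. In the other case use the
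ultrametric inequality and $|1/(m+1)|_v\le n$.
\end{proof}

Together the two lemmas gain one factor $\rho^{-1}$ for each unit of the weight of $n$.

\begin{proposition}\label{prop:local}
With $v$, $k$, $M$, $\nu$ and $n$ as above, and with no restriction on $\rho$,
$$\log|\nu(z^n)|_v\ \le\ C_1(k+\log M)+\bigl(C_1-w(n)\bigr)\log\rho.$$
\end{proposition}

\begin{proof}
Let $\ell\le k$ be least with $n\le d^\ell$, and write $n-1=\sum_{i<\ell}e_id^i$ in base $d$. Then
$$w(n)=\sum_{i<\ell}(d-1-e_i)\ \le\ (d-1)k.$$
If $\rho<\rho_0$, then \eqref{eq:monic} and \eqref{eq:basis} give $|\nu(z^n)|_v=|\nu(B_n)|_v\le M(3\rho_0)^{(d-1)k}$, while
$\rho^{w(n)}\le\rho_0^{(d-1)k}$. The claim follows in this case. From now on let $\rho\ge\rho_0$.

Let $t\ge1$ be the least integer with $\rho^t>4^kM^4$, so that $\rho^t\le4^kM^4\rho$. Let $j\ge0$ be the largest integer with $2td^j\le n$,
or $j=0$ if there is none. Then $j\le\ell$ and $n<2td^{j+1}$. The divisor $\nu$ has mass $0$ on every cell of level $j$: by Lemma
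\ref{lem:mass} in the first case, and because $\nu(1)=0$ in the second. So $\nu$ is a sum of at most $M$ divisors $[b]-[a]$, where $a\ne b$
lie in a common cell of level $j$.

Put
$$\sigma=\sum_{i<j}e_i,\qquad q=\sum_{j\le i<\ell}e_id^{\,i-j}=\Bigl\lfloor\frac{n-1}{d^j}\Bigr\rfloor\ <\ 2dt.$$
If $\ell>j$, then $n-1\ge d^{\ell-1}$, so $q\ge d^{\ell-j-1}\ge\ell-j$. Thus $\ell-j\le q$ in all cases, and
\begin{equation}\label{eq:weight}
(d-1)j-\sigma\ \ge\ w(n)-(d-1)(\ell-j)\ \ge\ w(n)-(d-1)q.
\end{equation}

Let $P$ be a polynomial with $P'=B_{n-1}$. Then $nP$ is monic of degree $n$, so $\nu(z^n)=n\,\nu(P)$ by \eqref{eq:monic}. For each of the
pairs $a,b$ above, Lemma \ref{lem:size} gives $|b-a|_v\le6\rho\,(2d/\rho)^{(d-1)j}$, and $|B_{n-1}(z)|_v\le(30\rho)^{\sigma+q}$ whenever
$|z-a|_v\le|b-a|_v$. By Lemma \ref{lem:meanvalue},
$$|\nu(z^n)|_v\ \le\ n^2M\cdot6\rho\,(2d/\rho)^{(d-1)j}\,(30\rho)^{\sigma+q}.$$
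Using $n\le d^k$, $\sigma\le(d-1)j\le(d-1)k$, $30^q\le\rho^q$ and \eqref{eq:weight}, we obtain
$$|\nu(z^n)|_v\ \le\ 6\,d^{2k}M\,(60d)^{(d-1)k}\,\rho^{\,1+(d+1)q-w(n)}.$$
Finally $\rho^{(d+1)q}\le(\rho^t)^{2d(d+1)}\le(4^kM^4\rho)^{2d(d+1)}$. Taking logarithms gives the claim.
\end{proof}

\subsection{The global estimate}
Summing the local estimates over the places bounds the weight.

\begin{theorem}\label{thm:gap}
Let $\theta>0$ and $k\ge1$. Let $\nu\ne0$ be a divisor over $\Kbar$ that is invariant under $\mathrm{Gal}(\Kbar/K)$ and supported on
$k$-confined points, with $\|\nu\|\le M$. If its order $n$ satisfies $1\le n\le d^k$, then
$$w(n)\ \le\ C_1+dC_1\,\frac{k+\log M}\theta.$$
\end{theorem}

\begin{proof}
By invariance $x=\nu(z^n)$ lies in $K^\times$, and $|x|_v\le1$ for $v\notin S$. For $v\in S$, embed $\Kbar$ into $\CC_v$ over $K$ and apply
Proposition \ref{prop:local}. The product formula and \eqref{eq:rho} give
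$$0\ \le\ \sum_{v\in S}n_v\log|x|_v\ \le\ C_1s\,(k+\log M)+\bigl(C_1-w(n)\bigr)\frac{s\theta}d.\qedhere$$
\end{proof}

\section{Pigeonholing and the proof of Theorem \ref{thm:factors}}\label{sec:count}

In this section we combine the roots of the irreducible factors into a divisor whose order cannot have small weight, and compare with
Theorem \ref{thm:gap}.

We first count the integers of small weight.

\begin{lemma}\label{lem:sparse}
Let $\tau\ge2$ and $W\ge0$. At most $(k+1)\,\tau^We^{2k/\tau}$ integers $n$ with $1\le n\le d^k$ have $w(n)\le W$.
\end{lemma}

\begin{proof}
Such an integer is $d^\ell-m$, where $0\le\ell\le k$ and $0\le m<d^k$ has digit sum at most $W$. The number of these $m$ is at most
$$\sum_{0\le e_0,\dots,e_{k-1}<d}\tau^{\,W-e_0-\dots-e_{k-1}}\ \le\ \tau^W(1-1/\tau)^{-k}\ \le\ \tau^We^{2k/\tau}.\qedhere$$
\end{proof}

Next we count the elements of $K$ in an adelic box. The bound is standard, and does not involve the discriminant of $K$.

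\begin{lemma}\label{lem:box}
Let $X_v\ge1$ for $v\in S$, and $X_v=1$ for $v\notin S$. At most $3^{[K:\QQ]}\prod_vX_v^{n_v}$ elements $x\in K$ satisfy $|x|_v\le X_v$ for
all $v$.
\end{lemma}

\begin{proof}
Define $Y\ge1$ by $Y^{[K:\QQ]}=\prod_vX_v^{n_v}$, and choose an integer $Q$ with $2Y<Q\le3Y$. The conditions at the finite places define a
fractional ideal $\mathfrak a$, and $\mathfrak a/Q\mathfrak a$ has $Q^{[K:\QQ]}$ elements. Suppose two of the elements in question differ by
$Qy$ with $y\in\mathfrak a$. Then $|y|_v\le2X_v/Q$ at the archimedean places, so $\prod_v|y|_v^{n_v}\le(2Y/Q)^{[K:\QQ]}<1$ and $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factors}]
Let $F_1,\dots,F_R$ be the distinct monic irreducible factors of $F$, and let $\nu_i$ be the sum of the $[\alpha]$ over the roots $\alpha$ of
$F_i$. Put
$$M=e^\theta d^k,\qquad W=C_1+dC_1\,\frac{k+\log M}\theta,\qquad\mathcal E=\{0\}\cup\{n:\ 1\le n\le d^k,\ w(n)\le W\}.$$
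Since $\tau\le\theta$, we have $W\le C_2(1+k/\tau)$. As $\log\tau>1$, Lemma \ref{lem:sparse} gives
\begin{equation}\label{eq:E}
\#\mathcal E\ \le\ 3k\,\tau^{C_2}\exp\Bigl((C_2+2)\,k\,\frac{\log\tau}\tau\Bigr).
\end{equation}

Consider the divisors $\nu=\sum_im_i\nu_i$ with integers $0\le m_i\le e^\theta$. There are at least $e^{\theta R}$ of them, and each has
$\|\nu\|\le M$. For $n\in\mathcal E$ the element $\nu(B_n)\in K$ is integral outside $S$, and by \eqref{eq:basis} it satisfies
$|\nu(B_n)|_v\le M(3\rho_v)^{(d-1)k}$ for $v\in S$. By Lemma \ref{lem:box} and \eqref{eq:rho}, the logarithm of the number of its possible
values is at most
$$s\log3+s\log M+(d-1)k\,s\Bigl(\log3+\frac\theta d\Bigr)\ \le\ C_3\,sk\theta.$$

Suppose that $R>C_3\,sk\,\#\mathcal E$. Then two of these divisors take the same value on $B_n$ for every $n\in\mathcal E$. Their difference
$\nu$ is non-zero and Galois invariant, it is supported on at most $d^k$ points, all $k$-confined, and $\|\nu\|\le M$. Let $n<d^k$ be its
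order. By \eqref{eq:monic} we have $\nu(B_n)=\nu(z^n)\ne0$, so $n\notin\mathcal E$. Thus $n\ge1$ and $w(n)>W$, which contradicts Theorem
\ref{thm:gap}. Hence $R\le C_3\,sk\,\#\mathcal E$, and \eqref{eq:E} gives the theorem.
\end{proof}

\section{Preperiodic points and the proofs of Theorems \ref{thm:main} and \ref{thm:periodic}}\label{sec:preperiodic}

In this section we apply Theorem \ref{thm:factors} to a product of minimal polynomials, and then to $f^n(z)-z$.

We count Galois orbits of confined points, a little more than is needed here, so that the result also serves in \S\ref{sec:small}.

\begin{proposition}\label{prop:orbits}
Let $0<\eps\le1$. There are $\theta_0,A>0$, depending only on $d$ and $\eps$, with the following property. Let $\theta\ge\theta_0$ and
$D\ge1$, put $R=\lfloor A\,s^{1+\eps}D^\eps\rfloor+1$, and let $k\ge1$ be least with $d^k\ge RD$. Then the $k$-confined points of degree at
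most $D$ form fewer than $R$ Galois orbits.
\end{proposition}

\begin{proof}
Put $\eps'=\eps/(1+\eps)$, $\theta_0=\theta_{\eps'}$ and $A=A_{\eps'}^{1+\eps}d^\eps$, in the notation of Theorem \ref{thm:factors}. Suppose
there were $R$ such orbits. The product of their minimal polynomials has degree at most $RD\le d^k$. Since $d^k\le dRD$,
\eqref{eq:factors} gives $R\le A_{\eps'}\,s\,(dRD)^{\eps'}$. As $1-\eps'=1/(1+\eps)$, this says $R\le A\,s^{1+\eps}D^\eps$, contrary to the
choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Preperiodic points are $k$-confined for every $k$, so Proposition \ref{prop:orbits} gives (i) with $C=A$. Each of the orbits has at most
$D$ elements, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Take $\theta_0=\max\{\theta_\eps,\ d\log\rho_0\}$ and $C=A_\eps$. By \eqref{eq:rho}, some $v\in S$ has $\rho_v\ge\rho_0$. Every periodic point
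$a\in\CC_v$ lies in $U_{v,1}$, so $|a|_v\ge\rho_v/2$ by Lemma \ref{lem:symbol}, and $|f'(a)|_v\ge\rho_v/(2d)>1$. By the chain rule
$(f^n)'(a)\ne1$, so the roots of $f^n(z)-z$ are simple. The bound for the number of factors is \eqref{eq:factors} with $k=n$. The factors of
degree at most $d^{(1-2\eps)n}$ therefore have at most $Cs\,d^{\eps n}d^{(1-2\eps)n}$ roots in all, which is (ii).
\end{proof}

\begin{remark}[Short periods]
The number of factors is polynomial in $n$ as long as $n$ does not exceed $\theta$. Indeed, for $3\le n\le\theta$, Theorem
\ref{thm:factors} with $\tau=k=n$ shows that $f^n(z)-z$ has at most $C_0\,s\,n^{2C_0+2}$ distinct irreducible factors. For $c\in\ZZ$ this is
the range $3\le n\le\log|c|$.
\end{remark}

\section{Small heights and iterated preimages}\label{sec:small}

In this section we prove Theorem \ref{thm:small}, by applying Proposition \ref{prop:orbits} to the beginning of a forward orbit.

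The canonical height $\hh_f(\alpha)=\lim_nd^{-n}h(f^n(\alpha))$ is Galois invariant, satisfies $\hh_f\circ f=d\,\hh_f$, and vanishes exactly
at the preperiodic points. It decomposes as
\begin{equation}\label{eq:height}
[K(\alpha):\QQ]\,\hh_f(\alpha)=\sum_vn_v\sum_{\alpha'}\lambda_v(\alpha'),
\end{equation}
where $\alpha'$ runs over the conjugates of $\alpha$ in $\CC_v$; see \cite{CG} and \cite[\S\S3.4, 3.5]{Sil}.

A point of small enough height is confined.

\begin{lemma}\label{lem:smallconfined}
Let $k\ge0$. If $[K(\alpha):\QQ]\,\hh_f(\alpha)\le d^{-k}\log\frac32$, then $\alpha$ is $k$-confined.
\end{lemma}

\begin{proof}
All terms in \eqref{eq:height} are non-negative, so for $v\in S$ Lemma \ref{lem:escape} applies to every conjugate. For $v\notin S$, Gauss's
lemma shows that the contribution of $v$ to \eqref{eq:height} is $n_v\log|x|_v$, where $x\in K$ is a coefficient of largest absolute value
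of the monic minimal polynomial of $\alpha$. This is either $0$ or at least $\log2$. So it is $0$, and all conjugates are integral at $v$.
\end{proof}

Now let $\theta\ge\theta_0$, and let $R$ and $k$ be attached to $D$ as in Proposition \ref{prop:orbits}. A point whose orbit begins with $R$
non-conjugate points cannot have very small height.

\begin{lemma}\label{lem:orbit}
Let $\alpha\in\Kbar$ have degree $D$, and suppose that no two of $\alpha,f(\alpha),\dots,f^{R-1}(\alpha)$ are conjugate. Then
$\hh_f(\alpha)\ge\exp(-C\,s^{1+\eps}D^\eps)$, where $C$ depends only on $d$ and $\eps$.
\end{lemma}

\begin{proof}
These $R$ points have degree at most $D$, so by Proposition \ref{prop:orbits} one of them is not $k$-confined. By Lemma
\ref{lem:smallconfined} and $[K:\QQ]\le s$, this gives $sD\,d^R\,\hh_f(\alpha)>d^{-k}\log\frac32$. The claim follows from $d^k\le dRD$ and
$R\le A\,s^{1+\eps}D^\eps+1$.
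\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
(i) The iterates of a non-preperiodic point have distinct canonical heights, so no two are conjugate. Apply Lemma \ref{lem:orbit}.

(ii) Implied constants may now depend on $K$, $f$, $b$ and $\eps$. Let $\alpha$ be a root of $f^n(z)-b$, of degree $D$. If $f^i(\alpha)$
and $f^j(\alpha)$ were conjugate with $0\le i<j\le n$, applying $f^{n-i}$ would give $f^{j-i}(b)=b$, which is excluded. So either $n<R$, or
Lemma \ref{lem:orbit} gives $d^{-n}\hh_f(b)\ge\exp(-C\,s^{1+\eps}D^\eps)$. In both cases $n\ll D^\eps$, which is the bound for the degrees.

It remains to count the factors. Suppose first that $|b|_v>1$ for some $v\notin S$. Then no root $\alpha$ is $0$-confined, so Lemma
\ref{lem:smallconfined} gives $[K(\alpha):\QQ]\,d^{-n}\hh_f(b)>\log\frac32$. Every factor thus has degree $\gg d^n$, and there are $O(1)$
factors.

Otherwise all roots are integral outside $S$. Choose an integer $n_0\ge0$ with $\lambda_v(b)\le d^{n_0}\log\frac32$ for all $v\in S$. We may
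assume that $m=n-n_0\ge1$, and by Lemma \ref{lem:escape} all roots are $m$-confined. Fewer than $2d^{n_0}$ factors have degree greater than
$d^m/2$. Collect the other distinct factors into groups of total degree at most $d^m$, closing a group as soon as its degree exceeds
$d^m/2$. There are at most $2d^{n_0}+1$ groups. After increasing $\theta_0$ so that $\theta_0\ge\theta_\eps$, \eqref{eq:factors} shows that
each group has at most $A_\eps s\,d^{\eps m}$ members. So there are $O(d^{\eps n})$ factors in all.
\end{proof}

\end{document}
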